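# APPROXIMATION BY EMBEDDED MINIMAL TORI IN THE FIVE-DIMENSIONAL SPHERE IN $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Runge theorem is proved for minimal Legendrian surfaces in $S^5\subset\mathbb C^3$. A surface given in its natural coordinate on a plane open set is a limit of embedded minimal tori if and only if it extends across the holes of that set. The spectral curves of tori are shown to be dense in every even genus.

## 1. Introduction.

Minimal Legendrian surfaces in $S^5$ are the links of special Lagrangian cones. Locally such a surface depends on arbitrary analytic functions. A compact torus, on the other hand, is determined by algebraic data, and these must satisfy transcendental rationality conditions. One may ask how much of the local freedom is left to tori.

Sharipov [1] reduced the immersion equations to the Tzitzéica equation and built finite-gap surfaces from the solutions found in [2]. He left periodicity as an implicit condition on the spectral curve. All tori are finite-gap (see [3, 4]). Tori of spectral genus 2 and 4 were found in [5–7], and those of Haskins [6] include embedded ones. Carberry and McIntosh [8] obtained immersed tori of every even spectral genus, with curves close to certain rational nodal curves. For constant mean curvature surfaces in $S^3$, Carberry and Schmidt [9] proved that the spectral curves of tori are dense. Recently Heller, Ouyang and Pedit [10] constructed embedded examples of high topological genus in $S^5$, while Luo, Ma and Yin [11] showed that the Clifford torus is the only embedded minimal Lagrangian torus in $\mathbb{CP}^2$.

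In this paper we describe the limits of tori among all local solutions, finite-gap or not. We show that every minimal Legendrian surface, near a point where its cubic form is nonzero, is a limit of embedded minimal tori. We also find the exact global condition (Theorem 1). On the way we show that the periodicity conditions hold on a dense set of spectral curves in each genus, and that generic tori of spectral genus at least 22 are embedded (Theorem 2). To our knowledge neither the approximation theorem nor the existence of embedded tori of large spectral genus was known.

Several tools are borrowed. Section 3 is the construction of [1, 2]. The degeneration in Section 4 is that of [8]; we redo the computation and show that it reaches every component of the space of curves. Section 6 uses the holomorphic potentials of [12, 13], the classical WKB recursion, and the link between constant potentials and polynomial Killing fields due to Burstall and Pedit [14]. Section 7 follows the blow-up method of Brezis and Merle [15], which was applied to the Tzitzéica equation in [16].

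## 2. Complexly normal minimal surfaces and their limits.

Let $\langle A,B\rangle=\sum A_i\bar B_i$. An immersion $r$ of a surface into the unit sphere $S^5$ is complexly normal, or Legendrian, if $\langle dr,r\rangle=0$. In a conformal coordinate $z$, with metric $2e^u|dz|^2$, minimal Legendrian immersions are described by
$$\langle r_z,r\rangle=\langle r_{\bar z},r\rangle=\langle r_z,r_{\bar z}\rangle=0,\qquad r_{z\bar z}=-e^u r.\tag{2.1}$$
The cubic form $Q\,dz^3$, $Q=\langle r_{zz},r_{\bar z}\rangle$, is holomorphic. It vanishes identically only for totally geodesic surfaces. The matrix $\mathbf F$ with columns $e^{-u/2}r_z$, $-e^{-u/2}r_{\bar z}$, $r$ is unitary, and its determinant is locally constant.

**Definition.** A solution $r$ of (2.1) on an open set $\Omega\subset\mathbb C$ is *normalized* if $Q=-1$ and $\det\mathbf F=1$. It is a *torus* if $\Omega=\mathbb C$ and its periods form a lattice. The torus is *embedded* if $r$ is injective modulo this lattice.

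Every minimal Legendrian torus becomes normalized after a change of $z$ and multiplication of $r$ by a constant of modulus one. The same holds for any minimal Legendrian surface near a point where $Q\ne0$.

Let $E_{ij}$ be the matrix units and put $H=\operatorname{diag}(1,-1,0)$,
$$N(f)=e^f(E_{13}+E_{32})+e^{-2f}E_{21},\qquad A(\zeta)=\tfrac12u_zH+\zeta^{-1}N(u/2).$$
For a matrix function of $\zeta$ write $X^*(\zeta)=X(1/\bar\zeta)^\dagger$. The frame $\mathbf F$ of a normalized immersion satisfies, at $\zeta=1$, the system
$$F_z=FA,\qquad F_{\bar z}=-FA^*.\tag{2.2}$$
For every $\zeta\neq0$ its compatibility condition is
$$u_{z\bar z}=e^{-2u}-e^u.\tag{2.3}$$

Locally uniform convergence of solutions of (2.1) implies convergence of all derivatives. Indeed, if the gradients were unbounded, rescaling would give a nonconstant harmonic map of the plane, contrary to equicontinuity. Elliptic estimates do the rest.

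For an open set $\Omega\subset\mathbb C$, let $\hat\Omega$ be the complement of that component of $(\mathbb C\cup\infty)\setminus\Omega$ which contains $\infty$. Thus $\hat\Omega$ is $\Omega$ with its holes filled, and its components are simply connected.

**Theorem 1.** *For a normalized immersion $r$ of an open set $\Omega\subset\mathbb C$ the following are equivalent:*

*(a) $r$ extends to a normalized immersion of $\hat\Omega$;*

*(b) $r$ is a locally uniform limit of normalized immersions of $\mathbb C$;*

*(c) $r$ is a limit of embedded normalized tori, locally uniformly with all derivatives.*

Condition (a) is automatic when the components of $\Omega$ are simply connected. So any finite collection of normalized discs, even intersecting ones, is approximated by a single embedded torus: translate their domains apart. A coordinate-free form of the theorem is given in Section 7.

## 3. Finite-gap surfaces and their periods.

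A *spectral curve* is a compact connected Riemann surface $\Gamma$ with the following data:

1. a function $\lambda$ with divisor $3P_0-3P_\infty$, simply ramified over $\mathbb C^*$;
2. a holomorphic involution $\sigma$ with $\lambda\circ\sigma=-\lambda$;
3. an antiholomorphic involution $\tau$ with $\lambda\circ\tau=1/\bar\lambda$, fixing all points over $|\lambda|=1$;
4. a branch $\zeta$ of $\lambda^{1/3}$ at $P_0$, transferred to $P_\infty$ by $\zeta\circ\tau=1/\bar\zeta$.

The involutions commute, and $\lambda$ is unramified over the unit circle. Let $O_1,O_2,O_3$ be the points over $\lambda=1$. Let $\operatorname{pr}:\Gamma\to Y=\Gamma/\sigma$, and let $p$ be the genus of $Y$. Then $\Gamma$ has genus $2p$, and $\nu=\lambda^2$ has degree 3 on $Y$. Spectral curves are deformed by moving the branch values of $\lambda$.

An effective divisor $D$ on $\Gamma\setminus\{P_0,P_\infty\}$ is *admissible* if $\tau D=\sigma D$ and
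$$D+\sigma D-P_0-P_\infty=(\omega),\qquad \omega=w\,d\lambda/\lambda,\tag{3.1}$$
where $w(P_0)=1/3$ and $w>0$ over the unit circle.

Such an $\omega$ is the sum of $d\lambda/(3\lambda)$ and a holomorphic differential on $Y$. The possible $\omega$ fill an open convex set in a real affine space of dimension $p$. The divisor is $D=D_++\sigma\tau D_+$, where $D_+$ is any lift of the $p$ zeros of $\omega$ on $Y$ with $|\nu|<1$. Hence $D$ can be continued along any small deformation of $\Gamma$. The divisors for which $\omega$ has simple zeros form a dense real-analytic manifold $\mathcal D$ of dimension $p$.

Consider functions $\varphi$ on $\Gamma\setminus\{P_0,P_\infty\}$ with poles bounded by $D$ such that $e^{-z/\zeta}\varphi$ and $e^{\bar z\zeta}\varphi$ are regular at $P_0$ and $P_\infty$ respectively, with values $c_0$ and $c_\infty$. By the Riemann–Roch theorem there is a nonzero one. The residue theorem on $\{|\lambda|<1\}$, applied to $\varphi\,\overline{\varphi\circ\tau}\,\omega$, gives
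$$c_0\bar c_\infty=\frac1{2\pi i}\oint|\varphi|^2\omega>0.$$
So the space of these functions is one-dimensional. In particular $D$ is nonspecial. The residues of $\varphi\,(\varphi\circ\sigma)\,\omega$ give $c_0^2=c_\infty^2$. Thus there is a unique such function $\psi(z,P)$ with
$$\psi=e^{z/\zeta}(1+O(\zeta))\ \text{ at }P_0,\qquad \psi=e^{-\bar z\zeta}(1+O(\zeta^{-1}))\ \text{ at }P_\infty.\tag{3.2}$$
It depends analytically on $z$, $D$ and $\Gamma$. Uniqueness shows that $\psi\circ\sigma=\overline{\psi\circ\tau}$, and that $\psi_{z\bar z}/\psi$ does not depend on $P$.

Put
$$r_D(z)=\bigl(\sqrt{w(O_i)}\;\psi(z,O_i)\bigr)_{i=1,2,3}.\tag{3.3}$$
For derivatives $\varphi,\varphi'$ of $\psi$, let $[\varphi,\varphi']$ be the sum of $\varphi\,\overline{\varphi'\circ\tau}\,w$ over a fibre of $\lambda$. It is holomorphic on $\mathbb C^*$, and at $0$ and $\infty$ only powers of $\zeta$ divisible by 3 survive in it. So (3.2) yields
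$$[\psi,\psi]=1,\qquad[\psi_z,\psi]=[\psi_{\bar z},\psi]=[\psi_z,\psi_{\bar z}]=0,\qquad[\psi_{zz},\psi_{\bar z}]=-\lambda^{-1}.$$
At $\lambda=1$ these relations give (2.1) and $Q=-1$. Here $e^u=|r_z|^2=|r_{\bar z}|^2$ is positive because $Q\neq0$. Thus $r_D$ is normalized up to a constant factor.

Let $\Lambda(\Gamma)$ be the group of those $\Delta\in\mathbb C$ for which there is a holomorphic function $\chi$ without zeros on $\Gamma\setminus\{P_0,P_\infty\}$, having the expansions (3.2) with $z=\Delta$ and equal to 1 at $O_1,O_2,O_3$. Then $\psi(z+\Delta)=\chi\,\psi(z)$, so $\Delta$ is a period of every $r_D$. In particular $\Lambda(\Gamma)$ is discrete. We call $\Gamma$ *closing* if $\Lambda(\Gamma)$ has rank two.

**Theorem 2.** *(i) For every $p$, closing curves are dense among spectral curves of genus $2p$.*

*(ii) Let $p\ge11$. For every spectral curve and almost every $D\in\mathcal D$, the map $r_D$ is injective on $\mathbb C/\Lambda(\Gamma)$. If $\Gamma$ is closing, $r_D$ is an embedded torus for an open dense set of $D$.*

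A closing curve carries a $(p-2)$-dimensional family of noncongruent tori (see [4, 8]). So embedded tori occur in families of arbitrarily large dimension. We do not claim that the bound $p\ge11$ is sharp. It imposes no restriction in Theorem 1.

## 4. Density of closing curves.

The branch values in $\mathbb C^*$ form $2p$ pairs $b,1/\bar b$. After a small deformation the segments $[b,1/\bar b]$ lie on distinct non-real rays. Over such a segment lie an unramified arc and a closed loop through the two ramification points. Indeed, the two lifts of the inner half that start at a ramification point end at fixed points of $\tau$, and $\tau$ continues them. Cutting along these loops and undoing the crosswise gluing, we get a covering branched only at $0$ and $\infty$. This is the $\zeta$-sphere.

So $\Gamma$ has the following model. Put $\alpha=2\pi/3$ and $\varepsilon=e^{i\alpha}$. For $j=1,\dots,p$, cut the $\zeta$-sphere along the two slits
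$$\zeta=\exp(s+i\theta_j\pm i\alpha),\qquad-\sqrt{t_j}\le s\le\sqrt{t_j},$$
and glue them crosswise. Do the same with their images under $\zeta\mapsto-\zeta$. Here $t_j>0$, and $0,\theta_1,\dots,\theta_p$ are distinct modulo $\pi/3$. Conversely, all such parameters give spectral curves, with $\sigma\zeta=-\zeta$, $\tau\zeta=1/\bar\zeta$ and $\zeta(O_i)=\varepsilon^{i-1}$. We keep $\theta$ in one connected component of its domain.

Let $dh$ be the differential of the second kind with principal part $d\zeta$ at $P_\infty$, no other poles, and zero periods around the slits. It has a single-valued odd primitive $h$ on the cut sphere. Put $h_j^\pm(s)=h(\exp(s+i\theta_j\pm i\alpha))$. At glued points $h_j^+$ and $h_j^-$ differ by a constant $U_j$. Therefore the functions
$$h_j^++h_j^-,\qquad (h_j^+-h_j^--U_j)\big/\sqrt{s^2-t_j}\tag{4.1}$$
are holomorphic across the slit. The sum of $h$ over the sheets is constant and odd, so $\sum h(O_i)=0$.

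The function $\chi=\exp(\Delta\,\overline{h\circ\tau}-\bar\Delta h)$ shows that $\Delta\in\Lambda(\Gamma)$ whenever all the numbers $\operatorname{Im}(\Delta\bar U_j)$ and $\operatorname{Im}(\Delta\overline{h(O_i)})$ lie in $\pi\mathbb Z$. Let $L$ be the real-linear map of $\mathbb C$ with $Lh(O_1)=1$ and $Lh(O_2)=\varepsilon$, and put $V_j=LU_j$. If all $V_j$ lie in $\mathbb Q+\mathbb Q\varepsilon$, then $\Gamma$ is closing.

The numbers $U_j$ and $h(O_i)$ are real-analytic on the connected domain of the parameters. So it is enough to find one point where $L$ is defined and the Jacobian of $(\theta,t)\mapsto V\in\mathbb C^p$ is nonzero. The map is then a local diffeomorphism on an open dense set, and Theorem 2(i) follows. We look for this point near $t=0$.

Let $m_j(s)$ be the part with negative powers in the Laurent series of $h_j^+-h_j^-$ on a fixed small circle $|s|=\text{const}$. By (4.1) the corresponding parts of $h_j^\pm$ are $\pm m_j/2$. The function $h-\zeta$ is odd and vanishes at $0$ and $\infty$. Hence, with $x=\log\zeta$,
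$$h=\zeta+\sum_j\frac1{4\pi i}\oint m_j(s)\left(\frac1{\sinh(x-i\theta_j-i\alpha-s)}-\frac1{\sinh(x-i\theta_j+i\alpha-s)}\right)ds.\tag{4.2}$$
The second condition in (4.1) says that
$$(h_j^+-h_j^--U_j)(1-t_j/s^2)^{-1/2}\quad\text{contains only positive powers of }s.\tag{4.3}$$

This is a linear system for the $m_j$ and $U_j$ in the space of absolutely convergent Laurent series. Its coefficients are analytic in $(\theta,t)$, also at $t=0$. At $t=0$ it prescribes $m_j$ directly and then $U_j$, so it is invertible. Thus the solution is analytic near $t=0$.

At $t=0$ we have $h=\zeta$, $U_j=i\sqrt3\,c_j$ with $c_j=e^{i\theta_j}$, and $h_j^+-h_j^--U_j=U_j(e^s-1)$. To first order in $t$, (4.3) says that $m_j=-t_jU_j/(2s)$, and that $U_j$ exceeds the constant term of $h_j^+-h_j^-$ by $t_jU_j/4$. Put
$$k(\phi)=\csc(\phi-\alpha)-\csc(\phi+\alpha),$$
$$n(\phi)=k(\phi+\alpha)-k(\phi-\alpha)=2\csc\phi-\csc(\phi-\alpha)-\csc(\phi+\alpha).$$
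Since $n$ is odd, (4.2) gives at $t=0$
$$\frac{\partial h}{\partial t_j}(e^{i\phi})=-\frac{\sqrt3}4c_j\,k(\phi-\theta_j),\qquad\frac{\partial U_j}{\partial t_j}=\frac{U_j}4,\qquad\frac{\partial U_m}{\partial t_j}=-\frac{\sqrt3}4c_j\,n(\theta_m-\theta_j)\quad(m\ne j).$$
The first formula shows that $\partial L/\partial t_j=c_j\beta_j$, where $\beta_j:\mathbb C\to\mathbb R$ is real-linear with coefficients rational in $c_j$.

At $t=0$ we have $V_m=i\sqrt3e^{i\theta_m}$. In the coordinates $\arg V_m$, $\log|V_m|$ the Jacobian therefore equals $\pm\det M$, where $M_{mj}=\partial\log|V_m|/\partial t_j$. The formulas above give
$$M_{jj}=\frac14,\qquad M_{mj}=\sin(\theta_m-\theta_j)\left(\frac{n(\theta_m-\theta_j)}4-\frac{\beta_j(i\sqrt3\,c_m)}{\sqrt3}\right)\quad(m\neq j).$$
Each entry $M_{mj}$ is a rational function of $c_m$ and $c_j$ alone.

Along the hypersurface $\theta_p-\theta_{p-1}=\alpha$ exactly two entries have poles, namely $M_{p,p-1}$ and $M_{p-1,p}$, and both poles are simple. So the coefficient of the double pole of $\det M$ is a nonzero multiple of the same determinant for $p-2$. For $p=0$ and $p=1$ the determinant is $1$ and $1/4$. By induction $\det M$ is a nonzero rational function. It cannot vanish identically on our component, which proves Theorem 2(i).

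## 5. Finite-gap surfaces without self-intersections.

Let $p\ge11$. By the Castelnuovo–Severi inequality, a curve whose function field is generated by functions of degrees $3$ and $d$ has genus at most $2(d-1)$. Since 3 is prime, it follows that
$$\text{every function of degree at most 6 on }Y\text{ is a rational function of }\nu.\tag{5.1}$$
In particular, effective divisors of degree 2 impose two conditions on holomorphic differentials, and those of degree 4 impose at least three.

The set of triples $(D,z_1,z_2)$ with $r_D(z_1)=r_D(z_2)$ is real-analytic, so it is a countable union of manifolds. By Sard's theorem, for almost every $D$ each such triple extends to a smooth family $z_1(D),z_2(D)$ over an open subset of $\mathcal D$. Since $\Lambda(\Gamma)$ is closed, it suffices to prove that $z_2-z_1\in\Lambda(\Gamma)$ on a dense subset of any such family.

For $a=1,2$ put $\psi_a=\psi(z_a(D),\cdot)$ and $\omega_a=\psi_a(\psi_a\circ\sigma)\,\omega$, and let $D_a=(\psi_a)+D$. Throughout the family $\psi_1=\psi_2$ at the six points over $\lambda=\pm1$. Let $\delta$ denote the total derivative along a tangent vector of $\mathcal D$, and let $\mathcal A$ be the Abel map of $\Gamma$. As usual, $\mathcal A(D_a)-\mathcal A(D)=\ell(z_a)$, where $\ell$ is real-linear and independent of $D$.

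**The differentials $\omega_1$ and $\omega_2$ coincide.** The differential $\eta=(\omega_1-\omega_2)/(\lambda-\lambda^{-1})$ is holomorphic and odd under $\sigma$. The differential
$$\bigl(\delta\psi_1\,(\psi_1\circ\sigma)-\delta\psi_2\,(\psi_2\circ\sigma)\bigr)\frac{\omega}{\lambda-\lambda^{-1}}$$
is meromorphic. It is regular at $P_0$, at $P_\infty$ and over $\lambda=\pm1$, so it has poles only on $D$. At a point of $D$ with local coordinate $x_j$ its residue is $\delta x_j\cdot\eta/dx$. By the residue theorem $\eta$ annihilates $\delta\mathcal A(D)$.

The map $\delta\omega\mapsto\delta D$ extends to an injective complex-linear map on $H^0(K_Y)$, and $D$ is nonspecial. So the vectors $\delta\mathcal A(D)$ span a complex space of dimension $p$. The even differentials annihilate this space, since $\mathcal A(D+\sigma D)$ is constant. By dimension they form its whole annihilator. Thus $\eta$ is both even and odd, and $\eta=0$.

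Write $\hat\omega=\omega_1=\omega_2$, and let $Z$ be its divisor of zeros on $Y$. Then $\operatorname{pr}_*D_1=\operatorname{pr}_*D_2=Z$. Therefore
$$D_1=R+S,\qquad D_2=R+\sigma S,$$
with $S$ and $\sigma S$ disjoint. The divisor $S$ is invariant under $\sigma\tau$. So it has even degree and no points over the unit circle. The function $\chi=\psi_2/\psi_1$ has divisor $\sigma S-S$ and satisfies $\chi\,(\chi\circ\sigma)=1$.

Let $I$ be the set of $i$ with $\psi_1(O_i)=0$. Then $\chi(O_i)=1$ for $i\notin I$, and $R\ge O_i+\sigma O_i$ for $i\in I$. We pass to a dense open set on which $I$ and the multiplicities of $Z$ are locally constant. There the points of $Z$ move smoothly. At a zero of $\hat\omega$ of order $m$, the differential $\delta\hat\omega$ vanishes to order at least $m-1$. It vanishes to order at least $m$ exactly when that zero is stationary. Put
$$E=\operatorname{pr}_*S+2\sum_{i\in I}\operatorname{pr}O_i\le Z,\qquad a=h^0(E-P_0-P_\infty)=h^0(K_Y-(Z-E)).$$
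All divisors on $Y$ below are $\tau$-invariant, and the sections we construct are real. So real dimensions can be counted as complex ones.

**The inequality $a\le2$.** We have $D_1+D_2=(D_1+\sigma D_1)+R-\sigma R$. If $\delta R=0$, it follows that $2\,\delta\mathcal A(D)=-\ell(\delta z_1+\delta z_2)$. Hence
$$\dim\{\delta:\ \delta R=0\}\le2.\tag{5.2}$$
In particular the map $\delta\mapsto\delta\hat\omega$ has rank at least $p-2$.

Let $X$ be the set of common points of $\operatorname{pr}_*R$ and $\operatorname{pr}_*S$. These are multiple zeros of $\hat\omega$, so $\delta\hat\omega\in H^0(K_Y-X)$. Their number $|X|$ is even, and four points impose at least three conditions. Therefore $|X|\le2$ and $h^0(K_Y-X)=p-|X|$.

If $\delta\hat\omega$ vanishes on $Z-E$ and the points of $X$ are stationary, then $\delta R=0$. By (5.2), the map from tangent vectors to $H^0(K_Y-X)/H^0(K_Y-(Z-E))$ has rank at least $p-2-|X|$. This quotient has dimension $p-|X|-a$. So $a\le2$.

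**The inequality $\deg E\le2$.** The function
$$G=\frac{\delta\chi}{\chi\,(\lambda-\lambda^{-1})}$$
is even and belongs to $H^0(Y,E-P_0-P_\infty)$. If $G=0$, then $\delta S=0$, and so $\delta\hat\omega\in H^0(K_Y-E)$. Using the rank of $\delta\mapsto\delta\hat\omega$, the Riemann–Roch theorem and $h^0(E)\le a+2$, we obtain
$$p-2\le a+h^0(K_Y-E)=a+h^0(E)+p-1-\deg E\le2a+p+1-\deg E.$$
Since $\deg E$ is even, $\deg E\le2a+2\le6$.

Suppose $a>0$. By (5.1), each nonzero element of $H^0(E-P_0-P_\infty)$ has the form $\nu/q(\nu)$ with $q$ quadratic. Its polar divisor has degree 6 and so equals $E$. Then $a=1$ and $\deg E=6>2a+2$, a contradiction. Thus $a=0$ and $\deg E\le2$.

**The norm of $\chi$.** The product $\operatorname{Nm}\chi$ of the values of $\chi$ over a fibre is a rational function of $\lambda$, equal to 1 at $\lambda=0$. Suppose $S\neq0$. Then $I$ is empty and $S=P+\sigma\tau P$, where $b=\lambda(P)$ has $|b|\ne1$. Hence
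$$\operatorname{Nm}\chi=\frac{(\lambda+b)(\lambda-1/\bar b)}{(\lambda-b)(\lambda+1/\bar b)}.$$
Its value at $\lambda=1$ must be 1. This forces $b=1/\bar b$, which is impossible.

So $S=0$ and $\operatorname{Nm}\chi\equiv1$. Since $|I|\le1$, we get $\chi(O_i)=1$ for all three $i$. Therefore $z_2-z_1\in\Lambda(\Gamma)$. For a closing curve, embeddedness is an open condition on $D$. Theorem 2 is proved.

## 6. Approximation by finite-gap surfaces.

Put $C=\operatorname{diag}(\varepsilon^{-1},\varepsilon,1)$ and $J=E_{12}+E_{21}+E_{33}$. A loop $X$ in $\mathfrak{sl}(3,\mathbb C)$ is *twisted* if
$$X(\varepsilon\zeta)=CX(\zeta)C^{-1},\qquad X(-\zeta)=-JX(\zeta)^TJ.$$
The loop $A$ in (2.2) is twisted. Let $\mathcal G$ be the corresponding group of loops $\{|\zeta|=1\}\to SL(3,\mathbb C)$ of Sobolev class $H^1$. Let $\mathcal G_+$ consist of the loops that extend holomorphically to the unit disc. Their values at $\zeta=0$ have the form $\operatorname{diag}(b,b^{-1},1)$. We use two facts from [12, 13].

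1. Every $\Phi\in\mathcal G$ is a product $FB$ with $F\in\mathcal G$ unitary and $B\in\mathcal G_+$. With $B(0)$ positive, the factors are unique and depend continuously on $\Phi$.
2. If $F$ solves (2.2) on a simply connected domain and $F(z_0)=I$, there is a smooth $\mathcal G_+$-valued $B$ with $B(z_0)=I$ such that $FB$ is holomorphic in $z$.

For $\Phi=FB$ put $\mathbf r[\Phi]=F(1)e_3\in S^5$. This point depends continuously on $\Phi$. It does not change when $\Phi$ is multiplied on the right by an element of $\mathcal G_+$.

A *potential* is a twisted series $\Theta=\zeta^{-1}N(f(z))+\sum_{m\ge0}q_m(z)\zeta^m$. In the second fact above, $(FB)^{-1}(FB)_z$ is a potential, holomorphic in $z$.

Let $r$ satisfy condition (a) of Theorem 1. Every compact subset of $\hat\Omega$ lies in a finite disjoint union $K\subset\hat\Omega$ of smoothly bounded closed discs $K_j$. We approximate $r$ uniformly on $K$ in three steps. After a translation, $0\notin K$ and $K\subset\{|z|<R_0\}$.

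**Polynomial potentials.** Join $0$ to points $z_j\in\partial K_j$ by polygonal arcs that are otherwise disjoint from each other and from $K$. Near $K_j$ solve (2.2) with $F_j(z_j)=I$. Then $r=\mathbf F(z_j)F_j(z,1)e_3$ there. Let $\Theta$ on $K_j$ be the holomorphic potential of $F_j$.

On an arc $z(t)$ define $\Theta$ by
$$\Theta\dot z=\zeta^{-1}N(f)\dot z-\zeta\,(N(f)\dot z)^\dagger,$$
with $f$ piecewise constant. The solution of $d\Phi=\Phi\Theta\,dz$, $\Phi(0)=I$, is unitary along the arc. Let $W_j$ be its value at $z_j$. On $K_j$ we then have $\mathbf r[\Phi]=W_j(1)F_j(z,1)e_3$.

Let $\operatorname{Re}f\to\pm\infty$ on suitably short pieces of the arc. In the limit such a piece contributes to $W_j(1)$ any prescribed factor $\exp(T-T^\dagger)$ with $T\in\mathbb C(E_{13}+E_{32})$ or $T\in\mathbb CE_{21}$. These factors generate $SU(3)$. We place such pieces at the start of the arc and put $f=0$ on the rest. In this way $W_j(1)$ can be made arbitrarily close to $\mathbf F(z_j)$.

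Next, make $f$ and the $q_m$ continuous by a bounded change on short parts of the arcs, and truncate the series in $\zeta$. The union of $K$ and the arcs has connected complement. By Mergelyan's theorem we may replace $f$ and the $q_m$ by polynomials. All these changes affect $\Phi$ arbitrarily little on $K$.

Put $N=N(0)$. Multiplying $\Phi$ on the right by $\operatorname{diag}(e^f,e^{-f},1)$ turns the leading coefficient of $\Theta$ into $N$. The constant term is a multiple of $H$, and $[N,E_{12}]=-H$. So a further factor $I+\zeta f_1(z)E_{12}$, with $f_1$ entire, removes the constant term. Finally, replace the entire coefficients by Taylor polynomials.

It now suffices to approximate $\mathbf r[\Phi]$ on $|z|\le R_0$, where
$$\Phi_z=\Phi\Theta,\qquad\Theta=\zeta^{-1}N+\sum_{m=1}^dq_m(z)\zeta^m,\qquad\Phi(0)=\Phi_0\in\mathcal G_+.$$
Here the $q_m$ are polynomials of degree at most $d$, and $\Phi_0$ is a polynomial in $\zeta$.

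**Constant potentials.** We look for a formal series $g=I+\sum_{n\ge1}g_n(z)\zeta^n$ with
$$g_z=g\Theta-\zeta^{-1}Ng.\tag{6.1}$$
Let $\parallel$ and $\perp$ denote components in the kernel and in the image of $\operatorname{ad}N$. Then (6.1) is solved by
$$g_n^\perp=(\operatorname{ad}N)^{-1}\Bigl(\sum_{m\ge1}g_{n-1-m}q_m-g_{n-1}'\Bigr)^{\!\perp},\qquad g_n^\parallel=\int_0^z\Bigl(\sum_{m\ge1}g_{n-m}q_m\Bigr)^{\!\parallel}dz.$$
If $\tilde g$ is another solution, then $y=\tilde gg^{-1}$ satisfies $y_z=\zeta^{-1}[y,N]$. By induction on the order, $y$ commutes with $N$. Both twisting symmetries permute the solutions of (6.1). Therefore the series $\zeta^{-1}g^{-1}Ng$ is twisted.

The coefficient $g_n$ is a polynomial of degree at most $(d+1)n$. Use the norm $|\sum p_lz^l|_R=\sum|p_l|R^l$. For $R\ge1$ the recursion gives
$$|g_n|_R\le\text{const}\cdot\bigl(n/R+R^{d+1}\bigr)\max_{m<n}|g_m|_R.$$
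Take a large integer $M$ and put $R=M^{1/(d+2)}$. Then
$$|g_n|_R\le a^n\quad(n\le M),\qquad a=\text{const}\cdot M^{(d+1)/(d+2)}=o(M).\tag{6.2}$$

Put $\rho=1/(8a)$ and $\|\sum X_n\zeta^n\|_\rho=\sum|X_n|\rho^n$. The estimates below are uniform for $|z|\le R_0$. Let $\hat g$ be the sum of the terms of $g$ of order at most $M$. By (6.2), $\|\hat g-I\|_{2\rho}\le1/3$, and $\hat g$ satisfies (6.1) up to an error of norm $O(M8^{-M})$ in $\|\cdot\|_\rho$. Put
$$b(z)=\Phi_0\,\hat g(0)^{-1}\hat g(z),\qquad\hat\eta=\zeta^{-1}\Phi_0\,\hat g(0)^{-1}N\,\hat g(0)\,\Phi_0^{-1}.$$
Then $e^{z\hat\eta}b$ equals $\Phi_0$ at $z=0$. It satisfies the equation for $\Phi$ up to an error $O(M8^{-M})$ in the potential.

Let $\eta$ be the sum of the terms of $\hat\eta$ of order less than $M$. It is twisted, its leading term is $\zeta^{-1}N(f)$ for a constant $f$, and $\|\eta-\hat\eta\|_\rho=O(a2^{-M})$. The norms of $\Theta$ and $\eta$ are $O(a)$. So Gronwall's inequality gives
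$$\|\Phi^{\pm1}\|_\rho\le e^{O(a)},\qquad\|e^{z\eta}b-\Phi\|_\rho\le2^{-M}e^{O(a)}.$$
Write $\Phi=FB$. The loops $B^{\pm1}$ are bounded in $H^1$, hence in $\|\cdot\|_\rho$. Since $a=o(M)$, we conclude that
$$F^{-1}e^{z\eta}\,b\,B^{-1}=I+\mathcal E,\qquad\|\mathcal E\|_\rho\to0\quad(M\to\infty).\tag{6.3}$$

We claim that (6.3) implies $\mathbf r[e^{z\eta}]\to\mathbf r[\Phi]$. Write $e^{z\eta}=\tilde F\tilde B$ and $T=F^{-1}\tilde F$. By reflection, $T$ is holomorphic on $\mathbb C^*$. On $|\zeta|=\rho$ we have $T=(I+\mathcal E)Bb^{-1}\tilde B^{-1}$. The last three factors are holomorphic and invertible inside this circle, and they fix $e_3$ at $\zeta=0$.

By a Neumann series, $I+\mathcal E=(I+\mathcal E_-)(I+\mathcal E_+)$. Here $\mathcal E_-$ has only negative powers, $\mathcal E_+$ has only nonnegative powers, and $\|\mathcal E_\pm\|_\rho\to0$. Thus $T_+=(I+\mathcal E_-)^{-1}T$ is entire and invertible, and $T_+(0)e_3=e_3+o(1)$.

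Since $T$ is unitary on $|\zeta|=1$, the maximum principle gives $|T_+^{\pm1}|\le1+o(1)$ in the unit disc. Then $|T^{\pm1}|\le1+o(1)$ on $|\zeta|=1/2$, and by reflection also on $|\zeta|=2$. So $|T_+e_3|\le1+o(1)$ on $|\zeta|=2$. Parseval's identity on that circle gives $T_+(1)e_3=e_3+o(1)$. Hence $T(1)e_3\to e_3$, which is the claim.

This argument uses only the smallness of $\mathcal E$. For fixed $M$ we may therefore replace $\eta$ by any twisted Laurent polynomial sufficiently close to it in $\|\cdot\|_\rho$.

**Spectral data.** For large $k$ the twisted polynomial $X=\zeta^{-6k}\eta-\zeta^{6k}\eta^*$ satisfies $X^*=-X$ and has degree $6k+1$ in $\zeta^{\pm1}$. Moreover $\zeta^{6k}X\to\eta$ in $\|\cdot\|_\rho$ as $k\to\infty$. Fix a large $k\ge2$. A small change of the terms of degree at most $6k$, preserving these symmetries, secures two properties:

1. the discriminant of $X(\zeta)$ has only simple zeros in $\mathbb C^*$;
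2. for $|\zeta|=1$, no eigenvector of $X(\zeta)$ has zero third component.

Indeed, the complex twisted polynomials of degree at most $6k$ realize every 1-jet in $\mathfrak{sl}(3,\mathbb C)$ at any given $\zeta\ne0$. A multiple zero of the discriminant at a given point is therefore a condition of complex codimension two. So the first property fails only on a proper algebraic subset. Similarly, the second property fails at a given $\zeta$ in real codimension two, and hence somewhere on the circle in codimension at least one.

The equation $\det(\mu-X)=0$ depends only on $\mu$ and $\lambda=\zeta^3$. It defines a smooth curve, which is completed to $\Gamma$ by two totally ramified points $P_0$ and $P_\infty$. With
$$\sigma(\lambda,\mu)=(-\lambda,-\mu),\qquad\tau(\lambda,\mu)=(1/\bar\lambda,-\bar\mu),$$
this is a spectral curve. It has $24k+4$ branch values in $\mathbb C^*$, so $p=6k+1\ge13$. Since $\mu$ is odd, the branch $\zeta$ can be chosen so that
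$$\zeta^{6k}\mu=\zeta^{-1}+O(\zeta)\ \text{ at }P_0,\qquad\zeta^{-6k}\mu=-\zeta+O(\zeta^{-1})\ \text{ at }P_\infty.$$

Let $v(P)$ be the left eigenvector of $X$ with $v_3=1$, and let $D$ be its polar divisor. The vector $v$ is regular at $P_0$ and $P_\infty$. Both $Jv(\sigma P)^T$ and $v(\tau P)^\dagger$ are right eigenvectors at $P$. Hence $\sigma D=\tau D$.

Let $w$ be the $(3,3)$ entry of the spectral projector $\operatorname{adj}(\mu-X)/\partial_\mu\det(\mu-X)$. On the smooth affine curve the adjugate matrix has rank one, and $d\lambda/\partial_\mu\det(\mu-X)$ has no zeros or poles. So (3.1) holds. We have $w(P_0)=1/3$, and $w>0$ over the unit circle by the second property. Thus $D$ is admissible.

Now write $\exp(z\zeta^{6k}X)=\tilde F\tilde B$ and put $\psi=v\tilde Fe_3$. The twisting makes $\psi$ single-valued on $\Gamma\setminus\{P_0,P_\infty\}$, and its poles are bounded by $D$. From
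$$\tilde F=\exp(z\zeta^{6k}X)\,\tilde B^{-1}=\exp(\bar z\zeta^{-6k}X)\,\tilde B^*$$
we read off the expansions (3.2). So $\psi$ is the function of Section 3.

The rows $\sqrt{w(O_i)}\,v(O_i)$, taken at $\zeta=1$, are orthonormal eigenvectors of the skew-Hermitian matrix $X(1)$. By (3.3),
$$\mathbf r[\exp(z\zeta^{6k}X)]=Ur_D(z)$$
with a constant unitary matrix $U$. Thus $r$ is approximated on $K$ by maps $Ur_D$ with $p\ge13$.

## 7. Limits of minimal tori.

We can now prove Theorem 1. Assume (a), and approximate $r$ on $K$ by $Ur_D$ as in Section 6. By Theorem 2(i), move $\Gamma$ slightly to a closing curve, continuing $D$ along with it. By Theorem 2(ii), move $D$ slightly so that the torus is embedded. Both changes are arbitrarily small on $K$.

Exhausting $\hat\Omega$, we get embedded tori that converge to $r$ locally uniformly, hence with all derivatives. Their determinants $\det\mathbf F$ tend to 1, so constant factors tending to 1 make them normalized. This proves (c). Clearly (c) implies (b).

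Assume (b), and let $u_n$ correspond to the approximating maps. The $u_n$ converge smoothly on $\Omega$. Each point of $\hat\Omega\setminus\Omega$ lies in a domain $\Omega'$ bounded by a smooth Jordan curve in $\Omega$. It suffices to bound $u_n$ locally in $\Omega'$ along a subsequence. Then (2.2) gives a subsequence converging on $\hat\Omega$, and its limit extends $r$.

Write (2.3) as $-\nabla^2u=4e^u-4e^{-2u}$ and put $\mathcal F(u)=4e^u+2e^{-2u}$. Let $\mathbf x$ be the position vector and $\mathbf n$ the outer normal. On any smooth bounded domain we have the Pohozaev identity
$$2\int\mathcal F(u)=\oint\Bigl((\mathbf x\cdot\nabla u)\,\partial_{\mathbf n}u-\tfrac12(\mathbf x\cdot\mathbf n)|\nabla u|^2+(\mathbf x\cdot\mathbf n)\,\mathcal F(u)\Bigr).\tag{7.1}$$
Applied to $\Omega'$, it bounds $e^{u_n}$ and $e^{-2u_n}$ in $L^1$, and hence also $u_n$. Pass to a subsequence for which $4e^{u_n}$ and $4e^{-2u_n}$ converge to measures.

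We use the inequality of [15]. If $v$ vanishes on the boundary of a disc and $0<\kappa<4\pi$, then
$$\int\exp\bigl(\kappa|v|/\|\nabla^2v\|_{L^1}\bigr)$$
is bounded in terms of $\kappa$ and the disc. It implies that $e^{|v|}\in L^s_{\rm loc}$ for all $s$ whenever $\nabla^2v\in L^1$.

Near a point where the two limit measures have total atom less than $\pi/2$, this inequality bounds $e^{u_n}$ and $e^{-2u_n}$ in $L^2$. The harmonic parts of the $u_n$ are controlled there by the $L^1$ bound. So $u_n$ is bounded near such a point. A subsequence therefore converges smoothly to a solution $u$ outside a finite set.

Let $z=0$ be an exceptional point, with atoms $m_+$ and $m_-$ of the two measures, and put $m=m_+-m_-$. Near this point
$$u=-\frac m{2\pi}\log|z|+v,\qquad-\nabla^2v=4e^u-4e^{-2u},$$
and both $e^u$ and $e^{-2u}$ are integrable.

If $m\ge0$, then $e^{-2u}\in L^2$. So $v$ is bounded below, and integrability of $e^u$ forces $m<4\pi$. If $m\le0$, then $e^u\in L^2$. So $v$ is bounded above, and integrability of $e^{-2u}$ forces $m>-2\pi$. In both cases Hölder's inequality gives $\nabla^2v\in L^s$ for some $s>1$, and hence $\nabla v\in L^2$.

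Choose radii $\varrho\to0$ along which $\varrho\oint_{|z|=\varrho}(|\nabla v|^2+\mathcal F(u))\to0$. Apply (7.1) to $u_n$ on $|z|<\varrho$. Letting $n\to\infty$ and then $\varrho\to0$, we obtain
$$2m_++m_-=\frac{m^2}{4\pi}.$$
The left side is at least $|m|$, and $|m|<4\pi$. So $m=0$, and then $m_+=m_-=0$. There are thus no exceptional points, and (a) follows. Theorem 1 is proved.

Finally, let $f$ be a minimal Legendrian immersion of a simply connected surface $\Sigma$. Call $f$ a *limit of tori* if it is a $C^\infty_{\rm loc}$ limit of immersions, defined on exhausting simply connected domains, that factor through minimal Legendrian tori.

**Corollary.** *Suppose $f$ is not totally geodesic. Then $f$ is a limit of tori if and only if $f=c\,r\circ z$, where $|c|=1$, $z$ is a local diffeomorphism of $\Sigma$ into a simply connected plane domain, and $r$ is a normalized immersion of that domain. The tori can always be taken embedded. In particular, a point of $\Sigma$ has a neighbourhood that is a limit of embedded tori if and only if the cubic form does not vanish at it.*

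*Proof.* Sufficiency and embeddedness follow from Theorem 1. Conversely, write the approximating maps as $c_n\,r_n\circ z_n$, where the $r_n$ are normalized tori and the $z_n$ preserve orientation. Their cubic forms $-dz_n^3$ have no zeros and converge to the cubic form of $f$. A zero of the latter would be isolated, with nonzero winding number, and would persist. So there is none.

After translations and passage to a subsequence, $c_n\to c$ and $z_n\to z$, where $z$ is a local diffeomorphism. The $r_n$ then converge on $z(\Sigma)$ to a normalized $r$ with $f=c\,r\circ z$. By Theorem 1, $r$ extends to the simply connected domain $\widehat{z(\Sigma)}$. $\square$

Projection to $\mathbb{CP}^2$ gives the same approximation by immersed minimal Lagrangian tori. By [11], embedded tori cannot be used there.
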